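\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\FF}{\mathsf{F}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
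\newcommand{\vac}{|0\rangle}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Zhu}{\operatorname{Zhu}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\DS}{\operatorname{DS}}

\title[Irreducible characters of $W$-algebras]{Twisted modules and irreducible characters of $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W^k(\fg,f)$ be the affine $W$-algebra of a basic classical Lie superalgebra, with arbitrary even nilpotent element and arbitrary level. We express the character of every simple lower-bounded module with finite-dimensional top space, twisted or untwisted, through the dimension of that space and one irreducible highest weight character of the affine Lie superalgebra. The proof rests on an equivalence between twisted $W^k(\fg,f)$-modules and affine Whittaker modules. We also prove that the twisted quantum reduction of highest weight modules is exact and preserves almost irreducibility. In particular, this settles the Ramond sector of the minimal $W$-superalgebras.
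\end{abstract}

\maketitle

\section{Introduction}

Let $\fg$ be a simple basic classical Lie superalgebra, possibly a Lie algebra, and $(f,x)$ a good pair with grading $\fg=\bigoplus_{j\in\frac12\Z}\fg_j$. Let $V^k(\fg)$ be the affine vertex superalgebra and $W^k(\fg,f)$ the affine $W$-algebra at level $k\in\C$ \cite{KRW}. Both carry a Hamiltonian operator $D$ giving weight $1-j$ to $\fg_j$. Choose an even semisimple element $\nu\in\fg_0\cap\fg^f$ with real eigenvalues, and a diagonalizable automorphism $g$ of $\fg$ with eigenvalues of modulus $1$ that preserves $f$, $x$, $\nu$ and the invariant form. Put
\begin{align*}
H=D-\ad\nu,\qquad \sigma=g\circ\mathrm{e}^{-2\pi iH},\qquad \fl=\fg^\sigma .
\end{align*}
Genra \cite{Genra} showed that $\Zhu_{g,H}V^k(\fg)\simeq U(\fl)$ and, for $\nu=0$, that $\Zhu_{g,H}W^k(\fg,f)$ is the finite $W$-algebra $U(\fl,f)$. This labels the simple lower-bounded $g$-twisted modules $N=\bigoplus_{r\geq0}N_r$ by their top spaces $N_0$. It leaves open how large the other spaces $N_r$ are. This is the irreducible character problem, studied since \cite{FKW,KRW,KW05}. Our main result, Theorem C, reduces it to the same problem for affine Lie superalgebras, for all $\fg$, $f$, $k$ and $g$.
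\smallskip

We begin with a general statement. Let $V$ be a vertex superalgebra with a \textit{Darboux pair} $(\fu,\fz)$ in the sense of Section \ref{sec:filt}. Roughly, $\fu$ and $\fz$ are strong generators along and across the symplectic leaf through a point of the associated variety. Let $\A(\fu)$ be the free field algebra of $\fu$, and $\Cl$ the Weyl--Clifford algebra of the $\sigma$-fixed elements of $\fu$ of $D$-weight $\frac12$.

\begin{thmA}[Theorems \ref{thm:darboux} and \ref{thm:equiv}]
There is a vertex superalgebra $W$, the slice of $V$, such that $V$ and $\A(\fu)\otimes W$ have isomorphic completions. Continuous lower-bounded $g$-twisted $V$-modules are equivalent to lower-bounded $g$-twisted $W$-modules with a commuting action of $\Cl$.
\end{thmA}

The model for Theorem A is Losev's decomposition theorem for finite $W$-algebras \cite{Losev10}. The splitting of free fields used in its proof goes back to Goddard and Schwimmer \cite{GS}.
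\smallskip

Let $\fm$ be the even part of $\fl_{\geq1}$. An $\fl$-module is \textit{Whittaker} if $a+(f|a)$ acts locally nilpotently for all $a\in\fm$. For $V=V^k(\fg)$, the algebra $\Cl$ is generated by $\fl_{1/2}$.

\begin{thmB}[Theorem \ref{thm:skryabin}]
The slice of $V^k(\fg)$ is $W^k(\fg,f)$. Lower-bounded $g$-twisted $V^k(\fg)$-modules that are Whittaker over $\fl$ are equivalent to lower-bounded $g$-twisted $W^k(\fg,f)$-modules with a commuting action of $\Cl$. The equivalence is compatible with quotients of $V^k(\fg)$.
\end{thmB}

This is an affine form of Skryabin's equivalence \cite{Skryabin}. For Lie algebras, closely related equivalences were obtained through categorical loop group actions by Raskin \cite{Raskin} for principal $f$, and by Dhillon and Raskin \cite{DR} for good even gradings.
\smallskip

For the next two theorems we assume that
\begin{align}\label{eq:odd}
\fl_{1/2}\ \text{is purely odd}.
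\end{align}
No module with finite-dimensional top space is lost by this: \eqref{eq:odd} holds for the Dynkin grading after a small perturbation of $\nu$ (Section \ref{sec:char}). For a simple $\fl$-module $E$, let $L(E)$ be the simple lower-bounded $g$-twisted $V^k(\fg)$-module with top space $E$. Fix a Borel subalgebra of $\fl_{\bar0}$, and let $\rho^\vee$ be half the sum of its positive coroots. Let $u$ run over a homogeneous basis of $\fg/\fg^f$, with parity $p(u)$ and $\sigma(u)=\mathrm{e}^{2\pi i\epsilon_u}u$, and set
\begin{align*}
R(q)=\prod_u\ \prod_{0<n\in\Z-\epsilon_u}\bigl(1-(-1)^{p(u)}q^n\bigr)^{(-1)^{p(u)}}.
\end{align*}

\begin{thmC}[Theorem \ref{thm:char}]
Let $N$ be a simple lower-bounded $g$-twisted $W^k(\fg,f)$-module with $\dim N_0<\infty$, and $L(P)$ a simple Whittaker module attached to it by Theorem B. There is a simple highest weight $\fl$-module $E$ with $\Ann E=\Ann P$, and for every such $E$,
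\begin{align}\label{eq:char}
\sum_r\dim N_r\,q^r=\dim N_0\cdot R(q)\cdot\sum_r q^r\lim_{t\to0^+}\frac{\tr_{L(E)_r}\mathrm{e}^{t\rho^\vee}}{\tr_E\mathrm{e}^{t\rho^\vee}} .
\end{align}
\end{thmC}

Irreducible characters were previously found by Arakawa for minimal $f$ in the untwisted sector \cite{Ar05}, for principal $f$ in Lie algebras \cite{Ar07}, and in type $A$ \cite{Ar11}. For Lie algebras with good even gradings, further cases are treated in \cite{Ar11,DR}. These works obtain $N$ by reducing a highest weight module. Theorem C needs no such realization, no even grading and no assumption that $f$ is principal in a Levi subalgebra. To our knowledge it is new already for untwisted modules when $\fg$ is a Lie algebra.

We do not compute the two inputs of \eqref{eq:char}. For Lie algebras at non-critical level, the character of $L(E)$ is given by Kazhdan--Lusztig polynomials \cite{KT}. The number $\dim N_0$ belongs to the theory of finite $W$-algebras; see \cite{Losev15}. If $N$ is a module over the simple quotient $W_k(\fg,f)$ and $f$ lies in the associated variety of $L_k(\fg)$, then $L(E)$ is an $L_k(\fg)$-module (Corollary \ref{cor:simple}).

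The idea of the proof is that $L(P)_r$ and $L(E)_r$ are the images of one and the same matrix over $U(\fl)/\Ann P$, and that both of their sizes are given by its rank over the Goldie quotient ring. The link between multiplicities and Goldie ranks is due to Joseph \cite{Joseph}. Embeddings of primitive quotients into matrices over Weyl skew fields were used by Losev and Premet \cite{Losev10,Premet}.
\smallskip

Finally, let $\DS^\bullet$ be the twisted quantum reduction of \cite{KW05}, defined on the category $\mathcal{O}$ of Section \ref{sec:DS}. Following \cite{KW08}, we call a module \textit{almost irreducible} if it is generated by its top space and every non-zero submodule meets the top space.

\begin{thmD}[Theorem \ref{thm:DS}, Corollary \ref{cor:DS}]
We have $\DS^i(M)=0$ for all $M\in\mathcal{O}$ and $i\neq0$. If $L(E)\in\mathcal{O}$, then $\DS^0(L(E))$ is zero or almost irreducible. If moreover $\fl_0$ is even and abelian and $\dim\fl_{1/2}\leq1$, then it is zero, simple, or a direct sum of two simple modules. The last case requires $\fl_{1/2}\neq0$.
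\end{thmD}

This is a twisted form of the conjectures of \cite{KRW,KW08}, and extends \cite{Ar05,Ar07,Ar11}. The last assertion covers all minimal $W$-superalgebras in the Ramond sector, where exactness and irreducibility of this kind were taken as a conjecture by Kac, M\"oseneder Frajria and Papi \cite{KMP}.
\smallskip

Section \ref{sec:slices} introduces slices and proves Theorem A. Section \ref{sec:W} identifies the slice of $V^k(\fg)$ and deduces Theorem B. Section \ref{sec:ranks}, which involves only $U(\fl)$, compares ranks of matrices on Whittaker and highest weight modules. Theorems C and D are proved in Section \ref{sec:applications}.

\section{Slices of vertex superalgebras}\label{sec:slices}

In this section, $V$ is a vertex superalgebra with Hamiltonian operators $H$ and $D$ and a diagonalizable automorphism $g$, all commuting. Their eigenvalues are real, half-integral and of modulus $1$, respectively. The word \textit{homogeneous} refers to $H$, $D$, $g$ and the parity.

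For twisted modules we use the notation of \cite[Section 3]{Genra}. A lower-bounded module is graded, $M=\bigoplus_{r\geq0}M_r$. If $\sigma(a)=\mathrm{e}^{2\pi i\epsilon_a}a$, the modes of $a$ are maps $a_n\colon M_r\to M_{r-n}$ with $n\in\Z+\epsilon_a$. Submodules and morphisms respect the grading and the parity. We allow $M_0=0$, but simple modules are normalized by $M_0\neq0$. Symmetric algebras and commutators are understood in the super sense.

\subsection{Darboux pairs}\label{sec:filt}

Let $\fu$ and $\fz$ be finite-dimensional homogeneous subspaces that together strongly generate $V$. Put $\wt=\frac12$ on $\fu$ and $\wt=1$ on $\fz$. For $p\in\frac12\Z$, let $\FF^pV$ be spanned by the vectors
\begin{align*}
a^1_{(-n_1-1)}\cdots a^s_{(-n_s-1)}\vac,\qquad a^i\in\fu\cup\fz,\quad n_i\geq0,\quad \sum_i(\wt a^i+n_i)\geq p .
\end{align*}

\begin{definition}
We call $(\fu,\fz)$ a Darboux pair if
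\begin{enumerate}[label=\textup{(D.\arabic*)}]
\item $(\FF^pV)_{(n)}\FF^qV\subset\FF^{p+q-n-1}V$ for all $p,q,n$, and $\vac\notin\FF^{1/2}V$,
\item the form on $\fu$ defined by $u_{(0)}v\equiv\langle u,v\rangle\vac$ modulo $\FF^{1/2}V$ is non-degenerate,
\item the eigenvalues of $D$ on $\fz$ are at least $1$.
\end{enumerate}
\end{definition}

Assume this from now on. It is convenient to reindex the filtration by
\begin{align*}
\KK^pV=\bigoplus_\Delta\FF^{p+\Delta}V\cap\operatorname{Ker}(D-\Delta),\qquad\text{so that}\quad(\KK^pV)_{(n)}\KK^qV\subset\KK^{p+q}V .
\end{align*}
A homogeneous generator $a$ of $D$-weight $\Delta$ lies in $\KK^{\kappa(a)}V$, where $\kappa(a)=\wt a-\Delta$. We have $\kappa\leq0$ on $\fz$.

Let $\widehat V$ be obtained by completing each homogeneous component of $V$. The products extend to $\widehat V$ by continuity. For homogeneous $a,b\in\widehat V$, the $D$-weight of $a_{(n)}b$ tends to $-\infty$ as $n\to\infty$, so its $\KK$-degree tends to $+\infty$. Hence the Borcherds identity holds in $\widehat V$, with convergent sums.

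Let $\A(\fu)$ be the vertex superalgebra freely generated by $\fu$ with $[u_\lambda v]=\langle u,v\rangle$. It is a polynomial superalgebra in the $u_{(n)}$ with $n<0$, on which the $u_{(n)}$ with $n\geq0$ act as partial derivatives.

\begin{lemma}\label{lem:gr}
We have $\gr V=\A(\fu)\otimes\overline W$, where $\overline W$ is the commutant of $\fu=\gr^{1/2}V$. It is strongly generated by its component $\overline W^1$, which is a quotient of $\fz$.
\end{lemma}

\begin{proof}
The modes of $\fu$ satisfy the canonical commutation relations on $\gr V$, and the $u_{(n)}$ with $n\geq0$ lower the degree. The Stone--von Neumann theorem gives the decomposition. Now $\gr^1V=\A(\fu)^1\oplus\overline W^1$ is spanned by $\A(\fu)^1$ and $\fz$. So $\fz$ maps onto $\overline W^1$, and $\fu$ and $\overline W^1$ strongly generate $\gr V$.
\end{proof}

\subsection{The decomposition theorem}

A \textit{free lift} is a linear map $s\colon\fu\to\widehat V$ preserving all gradings, with $s(u)\equiv u$ modulo $\FF^1$ and $[s(u)_\lambda s(v)]=\langle u,v\rangle$.

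\begin{theorem}\label{thm:darboux}\quad
\begin{enumerate}
\item Free lifts exist. Any two are conjugate under a convergent product of grading-preserving automorphisms $\exp y_{(0)}$ with $y\in\KK^{1/2}V$.
\item The commutant $W\subset\widehat V$ of a free lift is a vertex superalgebra with $\gr W=\overline W$ and $\KK^{1/2}W=0$. There is an isomorphism $(\A(\fu)\otimes W)^\wedge\simeq\widehat V$ preserving products, gradings and filtrations.
\item Suppose that homogeneity also refers to a $\Z$-grading of $V$, and that $d$ is an odd differential of degree $1$ preserving the filtration and the other gradings. If $(\gr^{1/2}V,d)$ is acyclic, then some free lift commutes with $d$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Consider the cohomology of the abelian Lie conformal superalgebra $\C[\partial]\otimes\fu$ with coefficients in $\gr V$. By \cite{BKV}, it is computed by $\widetilde C/\partial\widetilde C$, where $\widetilde C$ is the complex of continuous cochains of the annihilation algebra $\fu[t]$. By Lemma \ref{lem:gr}, $\widetilde C$ is the de Rham complex of the polynomial superalgebra $\A(\fu)$, tensored with $\overline W$. The operator $\partial$ acts linearly on the variables, so it commutes with contraction by the Euler vector field. The usual homotopy therefore descends to $\widetilde C/\partial\widetilde C$, and the cohomology vanishes in positive degrees. The homotopy respects all gradings.

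Suppose that $s\colon\fu\to V$ preserves the gradings, that $s(u)\equiv u$ modulo $\FF^1$, and that
\begin{align}\label{eq:approx}
s(u)_{(n)}s(v)-\delta_{n,0}\langle u,v\rangle\vac\in\FF^{p-n}V,\qquad n\geq0,
\end{align}
for some $p\geq\frac12$. For $p=\frac12$ this is automatic. By skew-symmetry and the Jacobi identity, the classes $c_n(u,v)\in\gr^{p-n}V$ of these elements form a $2$-cocycle. So there is $\beta\colon\fu\to\gr^{p+1/2}V$ with
\begin{align*}
u_{(n)}\beta(v)+\beta(u)_{(n)}v=-c_n(u,v).
\end{align*}
Lift $\beta$ to $\FF^{p+1/2}V$ and add it to $s$. The term quadratic in $\beta$ lies in $\FF^{2p-n}V$, so the new map satisfies \eqref{eq:approx} with $p+\frac12$ in place of $p$. The limit of this process is a free lift.

If two free lifts differ by a map into $\FF^{p+1/2}$ with $p\geq\frac12$, the leading term of the difference is a $1$-cocycle. It is therefore the leading term of $u\mapsto y_{(0)}u$ for some $y\in\FF^{p+1}V$ such that $y_{(0)}$ preserves the gradings. After applying $\exp y_{(0)}$, the lifts agree modulo $\FF^{p+1}$. Now iterate.

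(2) The modes of $s(\fu)$ satisfy the canonical commutation relations on $\widehat V$. Write $\xi^I$ for the monomials in the negative modes and $\partial_I$ for the dual divided derivatives. The Taylor projector $\sum_I(-1)^{|I|}\xi^I\partial_I$ converges on $\widehat V$, since $\xi^I$ has image in $\FF^{\wt\xi^I}$. It maps $\widehat V$ onto $W$, preserves the filtration, and induces the projection $\gr V\to\overline W$. Hence $\gr W=\overline W$.

By (D.3) and Lemma \ref{lem:gr}, $\KK^{1/2}W=0$, and $D$ has non-negative eigenvalues and finite-dimensional eigenspaces on $W$. Thus $a_{(n)}b=0$ for $a,b\in W$ and $n\gg0$, and $W$ is a vertex superalgebra. The homomorphism $\A(\fu)\otimes W\to\widehat V$ is bijective on associated graded spaces, hence on completions.

(3) Chain maps from the acyclic complex $\fu$ lift along surjections of complexes. So we can start the construction in (1) with a chain map. On $\gr V$, the differential preserves $\overline W$ and acts linearly on the variables of $\A(\fu)$, so it commutes with the homotopy. Thus each $\beta$ is a chain map, and we lift it to a chain map.
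\end{proof}

We call $W$ the \textit{slice} of $V$. By (1), it is unique up to isomorphism.

\subsection{Continuous modules}

A lower-bounded $g$-twisted $V$-module $M$ is \textit{continuous} if, for each $m\in M$ and each $n$, there is $p$ such that $a_nm=0$ for all homogeneous $a\in\KK^pV$.

In that case the action extends to $\widehat V$. The twisted Borcherds identity passes to the limit: one side involves finitely many products of modes, and on the other side the error has large $\KK$-degree, uniformly in the summation index. So $V$ and $\A(\fu)\otimes W$ have the same continuous modules.

Call $V$ \textit{linear} if it is freely generated by a basis of $\fu\oplus\fz$ and $a_{(n)}b\in\fu\oplus\fz\oplus\C\vac$ for generators $a,b$ and $n\geq0$. Let $\cU$ then be the enveloping algebra of the twisted modes of the generators, with the central element set to $1$. Let $\KK^p\cU$ be spanned by the products $a^1_{n_1}\cdots a^s_{n_s}$ with $\sum_i\kappa(a^i)\geq p$. Commutators do not lower $\kappa$. Hence $\KK^p\cU$ is spanned by the ordered products of this kind, for any order on the modes.

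The twisted Borcherds identity expresses $(a_{(-1)}b)_nm$ through products of modes of $a$ and $b$ and through the $(a_{(j)}b)_nm$ with $j\geq0$. It also expresses $a_lb_{n-l}m$ through the $(a_{(j)}b)_nm$ with $j\in\Z$. By induction on the length of monomials,
\begin{align}\label{eq:modes}
\operatorname{Span}\{a_nm\mid a\in\KK^pV,\ n\in\Z+\epsilon_a\}=\KK^p\cU\cdot m .
\end{align}

\begin{lemma}\label{lem:cont}
Let $V$ be linear. Then $M$ is continuous if and only if each vector is killed by all sufficiently long products of zero modes of even generators with $\kappa>0$.
\end{lemma}

\begin{proof}
The condition is necessary by \eqref{eq:modes}. For the converse, order the modes from left to right as follows: negative modes, zero modes that are odd or have $\kappa\leq0$, even zero modes with $\kappa>0$, positive modes. Fix $m$ and $n$. In an ordered monomial of degree $n$ that does not kill $m$, there are finitely many possibilities for the first and last groups, and the total $\kappa$ of the second group is bounded above. So if $p$ is large, the third group is a long product, applied to one of finitely many vectors.
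\end{proof}

Write $\fu^\sigma=\fu_-\oplus\fu_0\oplus\fu_+$ according to the sign of $\kappa$. The form pairs $\fu_-$ with $\fu_+$ and is non-degenerate on $\fu_0$. Let $\Cl$ be the Weyl--Clifford algebra of $\fu_0$, and $\cF$ the symmetric algebra on the modes $u_n$ with $u\in\fu$ and $n<0$.

\begin{theorem}\label{thm:equiv}
The functor $N\mapsto\cF\otimes S(\fu_-)\otimes N$ is an equivalence from lower-bounded $g$-twisted $W$-modules with a commuting degree-preserving action of $\Cl$ to continuous lower-bounded $g$-twisted $V$-modules.
\end{theorem}

\begin{proof}
We may replace $V$ by $\A(\fu)\otimes W$. Positive modes act locally nilpotently, so a lower-bounded module has the form $\cF\otimes M'$. Here $M'$ is a $W$-module with a commuting action of the zero modes of $\fu^\sigma$. Since $\KK^{1/2}W=0$,
\begin{align}\label{eq:KA}
\KK^p\A(\fu)\subset\KK^p(\A(\fu)\otimes W)\subset\KK^p\A(\fu)\otimes W .
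\end{align}
Moreover, $(a\otimes w)_nm=\sum_l\pm w_{n-l}a_lm$, where $l$ runs over a finite set depending only on $m$ and $n$. So continuity can be tested on $\A(\fu)$. By Lemma \ref{lem:cont}, it means that $\fu_+$ acts locally nilpotently. By the Stone--von Neumann theorem, this holds exactly when $M'=S(\fu_-)\otimes N$, where $N$ is the common kernel of $\fu_+$.
\end{proof}

\section{Affine $W$-algebras as slices}\label{sec:W}

We return to the notation of the introduction and put $\chi=(f|\cdot)$. Let $\widehat\fg=\widehat\fg_{<0}\oplus\widehat\fg_0\oplus\widehat\fg_{>0}$ be the Lie superalgebra of $g$-twisted modes of $V^k(\fg)$, split according to the sign of the mode index. It is a twisted affine Lie superalgebra. The algebra $\fl$ acts on each $M_r$ by $a\mapsto a_0-k(x+\nu|a)$; see \cite[Section 8.2]{Genra}.

\subsection{The slice of $V^k(\fg)$}

Identify $a\in\fg$ with the generator $\widetilde a=a+\chi(a)\vac$. This respects all gradings. Let $\fz=\fg^f\subset\fg_{\leq0}$, and let $\fu$ be a homogeneous complement of $\fg^f$ in $\fg$. We have
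\begin{align*}
[\widetilde a_\lambda\widetilde b]=\widetilde{[a,b]}-\chi([a,b])+k(a|b)\lambda .
\end{align*}
The subalgebra $\fg^f$ is the radical of $\chi([\cdot,\cdot])$. So if $\widetilde a_{(n)}$ is given the weight $\wt a-n-1$, commutators do not lower the weight. The PBW theorem now gives (D.1), and (D.2) and (D.3) are clear. Thus $(\fu,\fz)$ is a Darboux pair and $V^k(\fg)$ is linear. On $\fu\cap\fg_j$ we have $\kappa=j-\frac12$, so
\begin{align*}
\fu_+=\fl_{\geq1},\qquad\fu_0=\fl_{1/2}.
\end{align*}

Recall that $W^k(\fg,f)$ is the cohomology of $C=V^k(\fg)\otimes\Phi(\fg_{1/2})\otimes F(\fg_{>0})$. The last two factors are generated by free fields $\Phi_\alpha$ and $\varphi_\alpha,\varphi^\alpha$. The differential is $d=Q_{(0)}$, where
\begin{align}\label{eq:Q}
Q=\sum_\alpha(-1)^{p(\alpha)}\widetilde e_\alpha\varphi^\alpha+\sum_\alpha\Phi_\alpha\varphi^\alpha+(\text{a term cubic in the ghosts})
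\end{align}
and $\{e_\alpha\}$ is a homogeneous basis of $\fg_{>0}$. See \cite{KRW} or \cite[Section 8.3]{Genra}.

We use the following structure theorem \cite[Theorem 4.1]{KW04}. Let $J_b$ be the sum of $b$ and its ghost current. Then $W^k(\fg,f)$ is freely generated by cocycles $J^{\{a\}}$ of $D$-weight $1-j$, where $a$ runs over bases of the spaces $\fg^f\cap\fg_j$. The difference $J^{\{a\}}-J_a$ is a combination of normally ordered products of the $J_b$ with $b\in\fg_i$ and $j<i\leq0$, the $\Phi_\alpha$, and their derivatives.

\begin{proposition}\label{prop:slice}
The slice of $V^k(\fg)$ is isomorphic to $W^k(\fg,f)$, compatibly with $g$, $H$ and $D$.
\end{proposition}

\begin{proof}
Let $\fu_C$ be the span of $\fu$ and all $\Phi_\alpha,\varphi_\alpha,\varphi^\alpha$. Then $(\fu_C,\fg^f)$ is a Darboux pair of $C$. A free lift for $V^k(\fg)$ extends to one for $C$, so the two algebras have the same slice.

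By \eqref{eq:Q}, $Q\in\FF^1C$, so $d$ preserves the filtration. On $\fu_C$ it induces a complex
\begin{align*}
\operatorname{Span}\{\varphi_\alpha\}\longrightarrow\fg/\fg^f\oplus\fg_{1/2}\longrightarrow\operatorname{Span}\{\varphi^\alpha\}.
\end{align*}
The first map is injective because $\fg_{>0}\cap\fg^f=0$. The second is adjoint to the first, hence surjective. Goodness gives $\dim\fg/\fg^f+\dim\fg_{1/2}=2\dim\fg_{>0}$, so the complex is acyclic.

By Theorem \ref{thm:darboux} (3), $\widehat C\simeq(\A(\fu_C)\otimes W)^\wedge$, with $d$ preserving both factors. The cohomology of $\A(\fu_C)$ is $\C$. Also $d=0$ on $W$, which lies in ghost degree $0$. Hence the cohomology of $\widehat C$ is $W$, and we obtain a homomorphism $W^k(\fg,f)\to W$.

For reasons of $D$-weight, every term of $J^{\{a\}}-a$ contains a derivative or at least two factors. So $J^{\{a\}}\in\FF^1C$, and its symbol is congruent to $a$ modulo $\A(\fu_C)^1$. The images of the $J^{\{a\}}$ in $W$ therefore lift a basis of $\overline W^1\simeq\fg^f$, and the homomorphism is surjective. By the PBW theorem for $\gr C$, this basis generates $\overline W$ freely. Thus both sides have the same finite $D$-weight multiplicities, and the homomorphism is bijective.
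\end{proof}

\subsection{The equivalence}

\begin{theorem}\label{thm:skryabin}\quad
\begin{enumerate}
\item The functor of Theorem \ref{thm:equiv} is an equivalence from lower-bounded $g$-twisted $W^k(\fg,f)$-modules with a commuting action of $\Cl$ to lower-bounded $g$-twisted $V^k(\fg)$-modules that are Whittaker over $\fl$.
\item Let $\mathcal{V}$ be a quotient of $V^k(\fg)$ by a homogeneous ideal, with $f$ in its associated variety. Then its slice $W_{\mathcal V}$ is a non-zero quotient of $W^k(\fg,f)$, and the equivalence matches $W_{\mathcal V}$-modules with $\mathcal V$-modules.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from Lemma \ref{lem:cont}, Theorem \ref{thm:equiv} and Proposition \ref{prop:slice}.

For (2), note that $\FF^{1/2}V^k(\fg)$ is the preimage of the maximal ideal of the point $-f$ in the $C_2$-algebra. The associated variety is conic, so the defining ideal of $\mathcal V$ lies in $\FF^{1/2}V^k(\fg)$. Hence the image of $(\fu,\fz)$ is a Darboux pair of $\mathcal V$, and the image of a free lift is a free lift. The resulting map of slices is surjective on associated graded spaces, hence surjective. Apply Theorem \ref{thm:equiv} to both algebras.
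\end{proof}

\section{Ranks of matrices over primitive quotients}\label{sec:ranks}

From now on we assume \eqref{eq:odd}. The Lie algebra $\fk=\fl_{\bar0}$ is reductive and acts semisimply on $\fg$. It has the good even grading given by $x$, with $\fm=\fk_{>0}$. Let $\mathsf M$ be the unipotent group of $\fm$. We let $a\in\fm$ act on Whittaker $\fk$-modules by $a+\chi(a)$, and write $w(\cdot)$ for the dimension of the space of invariants. By Skryabin's theorem \cite{Skryabin}, a Whittaker $\fk$-module $P'$ is generated by its invariants, and
\begin{align}\label{eq:cofree}
P'\simeq\C[\mathsf M]^{\oplus w(P')}\quad\text{as $\fm$-modules}.
\end{align}
In particular, it is injective among locally nilpotent $\fm$-modules.

Fix a simple Whittaker $\fl$-module $P$ with $w(P)<\infty$, and put $A=U(\fl)/\Ann P$. The center of $U(\fk)$ has finite-dimensional image in $A$.

\subsection{Invariant matrices}

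The Noetherian superalgebra $A$ is prime. By Goldie's theorem, its quotient ring $\mathcal Q$ is either simple Artinian or a product of two simple Artinian rings exchanged by the parity automorphism.

An \textit{invariant matrix} is an even $\fk$-invariant element $\phi\in\Hom(X,X')\otimes A$, where $X$ and $X'$ are finite-dimensional $\Z_2$-graded semisimple $\fk$-modules. For an $A$-module $E$, it defines a $\fk$-linear map $\phi_E\colon X\otimes E\to X'\otimes E$.

The parity automorphism changes the matrix $\phi$ only by signs of rows and columns. So $\phi$ has the same rank over each simple factor of $\mathcal Q$. Hence there are integers $m>0$ and $n\geq0$ such that $\phi^{\oplus m}$ is equivalent over $\mathcal Q$ to the identity matrix $1_n$ bordered by zeros. Put
\begin{align*}
\rk\phi=n/m .
\end{align*}

\begin{proposition}\label{prop:whit}
$w(\Img\phi_P)=w(P)\rk\phi$.
\end{proposition}

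\begin{proof}
The element $x$ gives the polynomial ring $\C[\mathsf M]$ a positive grading. Let $\DD$ be the ring of series $\sum_{j\geq j_0}D_j$, where $D_j$ is a polynomial differential operator lowering the degree by $j$. It acts faithfully on $\C[\mathsf M]$. It is complete for a filtration whose associated graded ring is a Weyl algebra, so it is a Noetherian domain. Let $\mathbb K$ be its skew field of fractions.

Call a linear map between locally nilpotent $\fm$-modules \textit{differential} if it is killed by all sufficiently long iterated commutators with $\fm$. By the fundamental theorem on Hopf modules, the differential endomorphisms of $\C[\mathsf M]$ form $\C[\mathsf M]\cdot\End_\fm\C[\mathsf M]$. The second factor consists of series of invariant differential operators, so this space lies in $\DD$. By \eqref{eq:cofree}, differential maps between Whittaker modules with $w<\infty$ are therefore matrices over $\DD$. In particular,
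\begin{align*}
A\subset B:=\operatorname{Mat}_{w(P)}(\DD)\subset\End P .
\end{align*}

We claim that regular elements of $A$ are invertible over $\mathbb K$. Let $T$ be the set of $b\in B$ with $sb=0$ for some regular $s\in A$. By the Ore condition, $T$ is a left $A$-submodule and a right ideal of $B$, and it is $\Z_2$-graded. It is finitely generated as a right ideal, so $sT=0$ for a single regular $s$. If $T\neq0$, then $TP=P$ by simplicity, and so $sP=0$, which is impossible. Hence $T=0$, which proves the claim.

The embedding thus extends to $\mathcal Q\to\operatorname{Mat}_{w(P)}(\mathbb K)$, and $\phi_P$ has rank $w(P)\rk\phi$ over $\mathbb K$.

We compute this rank in a second way. The identification $P^{\oplus\dim X}\simeq X\otimes P$ is differential in both directions, and so is the one for $X'$. The kernel and the image of $\phi_P$ are Whittaker, hence injective. So, as a map of $\fm$-modules, $\phi_P$ is a split surjection onto $\Img\phi_P$ followed by a split injection. By \eqref{eq:cofree}, its rank over $\mathbb K$ is $w(\Img\phi_P)$.
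\end{proof}

\subsection{Highest weight modules}

Let $\mathfrak b$ be the chosen Borel subalgebra of $\fk$. By a simple highest weight $\fl$-module we mean a simple $\fl$-module whose restriction to $\fk$ lies in the BGG category of $\mathfrak b$. The next lemma is the theorem of Duflo and Musson \cite{Musson}. We give the argument because $\fl$ need not be simple.

\begin{lemma}\label{lem:duflo}
There is a simple highest weight $\fl$-module $E$ with $\Ann E=\Ann P$.
\end{lemma}

\begin{proof}
The $(A,U(\fk))$-bimodule $A$ has a finite filtration whose subquotients have a central character on the right. Since $A$ is prime, one subquotient $B$ is faithful on the left. It is a Harish-Chandra bimodule over $\fk$. Let $M(\lambda)$ be a dominant Verma module with the right central character of $B$. The map $B\to\Hom(M(\lambda),B\otimes_{U(\fk)}M(\lambda))$ is injective \cite[Theorem 5.9]{BG}. So $B\otimes_{U(\fk)}M(\lambda)$ is a faithful $A$-module in the BGG category of $\fk$. It has finite length, and by primeness one of its composition factors is faithful.
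\end{proof}

\begin{proposition}\label{prop:hw}
For every $E$ as in Lemma \ref{lem:duflo},
\begin{align*}
\lim_{t\to0^+}\frac{\tr_{\Img\phi_E}\mathrm{e}^{t\rho^\vee}}{\tr_E\mathrm{e}^{t\rho^\vee}}=\rk\phi .
\end{align*}
\end{proposition}

\begin{proof}
Let $\delta$ be the Gelfand--Kirillov dimension of $E$. If $\delta=0$, then $A=\mathcal Q$ and the assertion is clear. Assume $\delta>0$.

Let $E^{(l)}$ be the sum of the eigenspaces of $\rho^\vee$ whose eigenvalues have real part at least $-l$. By the theory of Hilbert series, $\dim E^{(l)}\sim c\,l^\delta$ and $\tr_E\mathrm{e}^{t\rho^\vee}\sim c\,\delta!\,t^{-\delta}$ with the same $c>0$. The same holds for $\Img\phi_E$, with a leading coefficient that may be zero. For a matrix $Y$ over $A$ with $a$ columns, put
\begin{align*}
\mu(Y)=\lim_l\frac{\dim Y\bigl((E^{(l)})^{\oplus a}\bigr)}{\dim E^{(l)}},
\end{align*}
the limit being taken along a fixed non-principal ultrafilter. Since $\phi_E$ preserves weights, the limit in the statement exists and equals $\mu(\phi)$.

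Each element of $A$ maps $E^{(l)}$ into $E^{(l+l_0)}$ for some $l_0$ independent of $l$, and $\dim E^{(l+l_0)}\sim\dim E^{(l)}$. It follows that $\mu$ is additive on block sums, that $\mu(YZ)\leq\min(\mu(Y),\mu(Z))$, and that $\mu(sYs')=\mu(Y)$ for $s,s'\in A$ with $\mu(s)=\mu(s')=1$.

The simply connected group $G$ of $[\fk,\fk]$ acts on $A$, $X$ and $X'$. As $\phi$ is invariant, its translate $\phi^\gamma$ differs from $\phi$ by invertible scalar matrices. So $\mu(\phi^\gamma)=\mu(\phi)$ for $\gamma\in G$.

We claim that if $s\in A$ is regular, then $\mu(s^\gamma)=1$ for $\gamma$ in a dense open subset of $G$. We use associated varieties in $\fk^*$ for the PBW filtration. The variety of $A$ is a union of nilpotent orbits and has dimension $2\delta$ \cite[Kapitel 10]{Jantzen}. It contains the variety of $E$, which also lies in $\mathfrak b^\perp$. For a nilpotent orbit $\mathbb O$ we have $\dim(\mathbb O\cap\mathfrak b^\perp)=\frac12\dim\mathbb O$ \cite[Theorem 3.3.7]{CG}. So each $\delta$-dimensional component of the variety of $E$ meets one of the orbits $\mathbb O_i$ of dimension $2\delta$ in the variety of $A$.

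Since $sA\simeq A$ and multiplicities are additive, the variety of $A/sA$ has dimension less than $2\delta$. Hence some $b\in sA$ has as its symbol a homogeneous element $y\in S(\fk)$ that does not vanish identically on any $\mathbb O_i$. For $\gamma$ in a dense open set, $y^\gamma$ does not vanish identically on any $\delta$-dimensional component of the variety of $E$.

Take a $\mathfrak b$-stable good filtration of $E$. The kernel of $y^\gamma$ on $\gr E$ lies in the largest $S(\fk)$-submodule of dimension less than $\delta$. So the kernel of $b^\gamma$ on $E^{(l)}$ has dimension $O(l^{\delta-1})$. Thus $\mu(b^\gamma)=1$ and $\mu(s^\gamma)=1$, as claimed.

Now clear denominators in the definition of $\rk\phi$. We get regular $s,s'\in A$ and matrices over $A$ with
\begin{align*}
s\,\phi^{\oplus m}s'=Y_1\,1_n\,Z_1,\qquad Y_2\,\phi^{\oplus m}Z_2=ss'\,1_n .
\end{align*}
Translate these identities by $\gamma$ with $\mu(s^\gamma)=\mu(s'^\gamma)=1$. The first gives $m\mu(\phi)\leq n$, and the second gives $m\mu(\phi)\geq n$.
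\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Irreducible characters}\label{sec:char}

We first explain why \eqref{eq:odd} is harmless. Let $x$ define the Dynkin grading. Let $\mathfrak t\ni\nu$ be a Cartan subalgebra of the reductive Lie algebra of even $g$-fixed elements of $\fg_0\cap\fg^f$. If $\nu$ is generic among the real elements of $\mathfrak t$, then $\fl$ centralizes $\mathfrak t$. So $f$ is distinguished in $\fk$, hence even by the Bala--Carter theorem, and \eqref{eq:odd} holds.

The algebra $\mathfrak t$ acts on a simple module with finite-dimensional top space semisimply, by zero modes. A small change of $\nu$ in $\mathfrak t$ does not change the sign of any non-zero mode index of the generators. So the module remains lower-bounded with finite-dimensional top space.

Let $N$ be a simple lower-bounded $g$-twisted $W^k(\fg,f)$-module with $\dim N_0<\infty$. By \eqref{eq:odd}, $\Cl$ is finite-dimensional. Choose a minimal non-zero $\Cl$-stable submodule $\widetilde N\subset\Cl\otimes N$. It is a finite sum of copies of $N$, up to parity, and $\widetilde N=N$ if $\fl_{1/2}=0$. By Theorem \ref{thm:skryabin}, the $V^k(\fg)$-module
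\begin{align*}
M=\cF\otimes S(\fu_-)\otimes\widetilde N
\end{align*}
is simple. Hence $M=L(P)$ for the simple Whittaker $\fl$-module $P=M_0$.

\begin{theorem}\label{thm:char}
We have $w(P)<\infty$, and \eqref{eq:char} holds for every simple highest weight $\fl$-module $E$ with $\Ann E=\Ann P$. Such a module $E$ exists.
\end{theorem}

\begin{proof}
The spaces $N_r$ are finite-dimensional, since $W^k(\fg,f)$ has finitely many strong generators. Filter $M$ by the $\kappa$-degree of the factor $\cF\otimes S(\fu_-)$. On each $M_r$ this filtration is exhaustive and its degrees are bounded above.

Let $a\in\fm$ be homogeneous. Then $\widetilde a-s(a)$ has $\KK$-degree greater than $\kappa(a)$. By \eqref{eq:KA}, $a+\chi(a)$ acts on $\gr M_r$ as the zero mode of $s(a)$. These zero modes are the partial derivatives in the even variables of $S(\fu_-)$. Also $\kappa([a,b])>\kappa(a)+\kappa(b)$ on $\fm$. So the associated graded of the Chevalley--Eilenberg complex of $\fm$ with coefficients in $M_r$ is a de Rham complex, with cohomology only in degree $0$. The character of $\cF$ is $R(q)^{-1}$. With $b=\dim(\fl_{\geq1})_{\bar1}$, we obtain
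\begin{align*}
\sum_r w(M_r)\,q^r=2^b\,R(q)^{-1}\sum_r\dim\widetilde N_r\,q^r .
\end{align*}
In particular $w(P)<\infty$, so $E$ exists by Lemma \ref{lem:duflo}, and
\begin{align}\label{eq:count}
\sum_r\frac{\dim N_r}{\dim N_0}\,q^r=R(q)\sum_r\frac{w(L(P)_r)}{w(P)}\,q^r .
\end{align}

Let $X=U(\widehat\fg_{<0})_{-r}$ and $X'=U(\widehat\fg_{>0})_r^*$. These are finite-dimensional. Multiplication, followed by the PBW projection onto $U(\fl)$, defines the Shapovalov matrix $\phi\in\Hom(X,X')\otimes U(\fl)$. It is invariant. For every simple $\fl$-module $E'$, the space $L(E')_r$ is the quotient of $X\otimes E'$ by the vectors killed by $U(\widehat\fg_{>0})_r$. So $L(E')_r\simeq\Img\phi_{E'}$ as $\fk$-modules. By Propositions \ref{prop:whit} and \ref{prop:hw},
\begin{align*}
\frac{w(L(P)_r)}{w(P)}=\rk\phi=\lim_{t\to0^+}\frac{\tr_{L(E)_r}\mathrm{e}^{t\rho^\vee}}{\tr_E\mathrm{e}^{t\rho^\vee}} .
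\end{align*}
Substitute this into \eqref{eq:count}.
\end{proof}

Let $L_k(\fg)$ and $W_k(\fg,f)$ denote the simple graded quotients.

\begin{corollary}\label{cor:simple}
Suppose that $f$ lies in the associated variety of $L_k(\fg)$ and that $N$ is a $W_k(\fg,f)$-module. Then the module $L(E)$ in \eqref{eq:char} is a $g$-twisted $L_k(\fg)$-module.
\end{corollary}

\begin{proof}
The slice of $L_k(\fg)$ is a non-zero graded quotient of $W^k(\fg,f)$, so it maps onto $W_k(\fg,f)$. By Theorem \ref{thm:skryabin} (2), $L(P)$ is an $L_k(\fg)$-module. Hence $\Ann E=\Ann P$ contains the kernel of $U(\fl)\to\Zhu_{g,H}L_k(\fg)$. Apply the twisted Zhu theorem \cite[Theorem 2.30]{DK}.
\end{proof}

\subsection{Twisted quantum reduction}\label{sec:DS}

Let $\mathcal O$ be the category of lower-bounded $g$-twisted $V^k(\fg)$-modules $M$ on which $\fl_{\leq0}$ acts locally finitely, and such that $\bigoplus_{r'\leq r}M_{r'}$ is finitely generated over $U(\fl)$ for every $r$. By \eqref{eq:odd}, each $M_r$ is then finitely generated over $U(\fm)$.

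Let $\Sigma$ be a simple supermodule over the Clifford algebra of zero modes of $\Phi(\fg_{1/2})$, and $\Phi^{\mathrm{tw}}$ the twisted Fock module with top space $\Sigma$. Let $F^{\mathrm{tw}}$ be the twisted Fock module of $F(\fg_{>0})$ generated by a vector of ghost degree $0$ that is killed by the positive modes and by the zero modes $\varphi^\alpha_0$. Set
\begin{align*}
C(M)=M\otimes\Phi^{\mathrm{tw}}\otimes F^{\mathrm{tw}},\qquad\DS^i(M)=H^i(C(M),Q_0).
\end{align*}
Each $\DS^i(M)$ is a lower-bounded $g$-twisted $W^k(\fg,f)$-module. The complex $C(M)_0$ computes Lie superalgebra homology, so
\begin{align}\label{eq:top}
\DS^0(M)_0=H_0(\fl_{>0},M_0\otimes\Sigma),
\end{align}
where $\fl_{>0}$ acts on $\Sigma$ through $\chi$ and the Clifford generators.

Let $\fa\subset U(\fm)$ be the ideal generated by all $a+\chi(a)$. It has a centralizing sequence of generators, and hence the Artin--Rees property \cite[Section 4.2]{MR}. So on finitely generated modules, $\fa$-adic completion is exact and the $\fa$-adic topology restricts to that of any submodule.

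A decreasing filtration $\KK^pM$ by graded subspaces is \textit{good} if $\KK^p\cU\cdot\KK^qM\subset\KK^{p+q}M$ and, for each $r$, it defines the $\fa$-adic topology on $M_r$ and satisfies $\KK^pM_r=M_r$ for $p\ll0$. By \eqref{eq:modes}, $\gr M$ is then a twisted $\gr V^k(\fg)$-module.

\begin{lemma}\label{lem:good}
A finitely generated $M\in\mathcal O$ has a good filtration. If $M=L(E)$, there is a good filtration such that $\gr M$ is generated by its top space. There is also one such that every non-zero submodule of $\gr M$ meets the top space.
\end{lemma}

\begin{proof}
Let $B$ be a finite set of homogeneous generators, taken in $E$ if $M=L(E)$. Put $\KK^pM=\KK^p\cU\cdot B$. Then $\gr M$ is generated by the symbols of $B$. As $p\to-\infty$, the $U(\fm)$-submodules $\KK^pM_r$ exhaust the Noetherian module $M_r$, so they reach it. This also gives $\fa^nM_r\subset\KK^pM_r$ for $n\gg0$. For the opposite inclusion, use ordered monomials with the zero modes of $\fm$ on the left. As in Lemma \ref{lem:cont}, the total $\kappa$ of the remaining factors is bounded above. So $\KK^pM_r\subset\fa^nM_r$ for $p\gg0$.

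For the last assertion, keep this filtration on $E=M_0$ and define a new one by
\begin{align*}
\KK^pM_r=\{m\in M_r\mid(\KK^q\cU)_r\,m\subset\KK^{p+q}E\ \text{for all}\ q\},
\end{align*}
where $(\KK^q\cU)_r$ is the part that lowers the degree by $r$. It is compatible with $\cU$. By the PBW theorem, it suffices to test the finitely many ordered monomials in $U(\widehat\fg_{>0})_r$. So the new filtration is induced by the embedding of $\fk$-modules $M_r\subset U(\widehat\fg_{>0})_r^*\otimes E$ from a tensor product filtration. The latter defines the $\fa$-adic topology, because $\fm$ acts nilpotently on the first factor. By the Artin--Rees property, the new filtration is good. By construction, every non-zero element of $\gr M_r$ is sent to a non-zero element of $\gr E$ by one of these monomials.
\end{proof}

\begin{theorem}\label{thm:DS}
Let $M\in\mathcal O$. Then $\DS^i(M)=0$ for $i\neq0$, and each $\DS^0(M)_r$ is finite-dimensional. If $M=L(E)$, then $\DS^0(M)$ is zero or almost irreducible, with top space \eqref{eq:top}.
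\end{theorem}

\begin{proof}
The complex $C(M)_r$ depends only on the $M_{r'}$ with $r'\leq r$, so we may assume that $M$ is finitely generated. Choose a good filtration. Together with the $\kappa$-gradings of the Fock modules, it filters $C(M)$. Let $\widehat C(M)$ be the completion, taken for each $r$ and each ghost degree.

\textit{Step 1: completion does not change the cohomology.} For $a\in\fm$, the operator $[Q_0,(\varphi_a)_0]$ is the sum of $a+\chi(a)$, acting on $M$, and a ghost current. These operators form an action of $\fm$ that commutes with $Q_0$ and is zero on cohomology. For fixed $r$ and ghost degree, only a finite-dimensional part of the Fock modules occurs, and the ghost currents act nilpotently on it. So $C(M)_r$ is a complex of finitely generated $U(\fm)$-modules, and $\widehat C(M)_r$ is its completion at the augmentation ideal. The cohomology groups are finitely generated with trivial action. Hence they are finite-dimensional, and by exactness they are unchanged by completion.

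\textit{Step 2: the associated graded complex.} The $\kappa$-degree is bounded below on $\gr M_r$, so the zero modes of $\fu_-$ act locally nilpotently. By Lemma \ref{lem:gr} and the Stone--von Neumann theorem,
\begin{align*}
\gr M=\cF\otimes S(\fu_+)\otimes N',
\end{align*}
where $N'$ is a $\overline W$-module with a commuting action of $\Cl$. The differential of $\gr C(M)$ is the zero mode of the quadratic part of \eqref{eq:Q}. So $\gr C(M)$ is a tensor product of two complexes.

The first is the symmetric algebra on the negative modes of $\fu_C$ and its zero modes with $\kappa>0$. Its cohomology is $\C$, because every homogeneous part of $\fu_C$ is acyclic.

The second is the Koszul complex computing the homology of $N'\otimes\Sigma$ for the diagonal action of the odd abelian algebra $\fl_{1/2}$. This is an isotropic subspace in a non-degenerate Clifford algebra acting on $N'\otimes\Sigma$, so its exterior algebra acts freely. The cohomology is thus concentrated in degree $0$, where it equals
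\begin{align*}
N''=H_0(\fl_{1/2},N'\otimes\Sigma).
\end{align*}
Since $\Cl$ is a finite-dimensional simple superalgebra, $N'$ and $N''$ have isomorphic non-zero multiples as $\overline W$-modules, up to parity.

The filtration of $\widehat C(M)$ is complete and exhaustive. With Step 1, we get $\DS^i(M)=0$ for $i\neq0$ and $\gr\DS^0(M)=N''$, where the filtration is finite on each $\DS^0(M)_r$.

\textit{Step 3: almost irreducibility.} By the proof of Proposition \ref{prop:slice}, the symbols of the $J^{\{a\}}$ form a basis of $\overline W^1$, up to closed elements of $\A(\fu_C)^1$. The latter are exact. So the modes of the $J^{\{a\}}$ induce on $N''$ the action of the generators of $\overline W$.

Let $M=L(E)$. For the first filtration of Lemma \ref{lem:good}, $\gr M$ is generated by its top space. Then so are $N'$, $N''$ and $\DS^0(M)$. For the second filtration, every non-zero submodule of $\gr M$ meets the top space. The same then holds for $N'$, for $N''$ and, by taking symbols, for $\DS^0(M)$. The module $\DS^0(M)$ does not depend on the filtration, so it has both properties.
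\end{proof}

\begin{corollary}\label{cor:DS}
Suppose that $\fl_0$ is even and abelian, and let $L(E)\in\mathcal O$. If $\fl_{1/2}=0$, then $\DS^0(L(E))$ is zero or simple. If $\dim\fl_{1/2}=1$, it is zero, simple, or the direct sum of a simple module and its parity shift.
\end{corollary}

\begin{proof}
The module $E$ is generated over $U(\fl_{>0})$ by one vector, so \eqref{eq:top} is a quotient of $\Sigma$. If $\fl_{1/2}=0$, it has dimension at most $1$.

If $\dim\fl_{1/2}=1$, then $\Sigma$ has dimension $1|1$ and has an odd automorphism, which induces one of $\DS^0(L(E))$. So the top space is zero, simple, or the sum of two invariant lines exchanged by this automorphism.

In an almost irreducible module, a simple summand of the top space generates a simple submodule. The assertion now follows from Theorem \ref{thm:DS}.
\end{proof}

The hypotheses hold whenever $\fl$ is a Lie algebra in which $f$ is principal. They also hold for a minimal nilpotent element $f=e_{-\theta}$ of any $\fg$, in the untwisted sector $g=1$ and in the Ramond sector $g=\mathrm{e}^{2\pi iD}$. Indeed, for generic $\nu$ the roots of $\fl$ are among $\pm\theta$ and $\pm\theta/2$, so $[\fl,\fl]$ is $\mathfrak{sl}_2$ or $\mathfrak{osp}(1|2)$.

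\begin{thebibliography}{KRW}

\bibitem[A1]{Ar05} T. Arakawa, \textit{Representation theory of superconformal algebras and the Kac--Roan--Wakimoto conjecture}, Duke Math. J. \textbf{130} (2005).

\bibitem[A2]{Ar07} T. Arakawa, \textit{Representation theory of $W$-algebras}, Invent. Math. \textbf{169} (2007).

\bibitem[A3]{Ar11} T. Arakawa, \textit{Representation theory of $W$-algebras, II}, Adv. Stud. Pure Math. \textbf{61} (2011).

\bibitem[BKV]{BKV} B. Bakalov, V. Kac, A. Voronov, \textit{Cohomology of conformal algebras}, Comm. Math. Phys. \textbf{200} (1999).

\bibitem[BG]{BG} J. Bernstein, S. Gelfand, \textit{Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}, Compositio Math. \textbf{41} (1980).

\bibitem[CG]{CG} N. Chriss, V. Ginzburg, \textit{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem[DK]{DK} A. De Sole, V. Kac, \textit{Finite vs affine $W$-algebras}, Jpn. J. Math. \textbf{1} (2006).

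\bibitem[DR]{DR} G. Dhillon, S. Raskin, \textit{Localization for affine $W$-algebras}, Adv. Math. \textbf{413} (2023).

\bibitem[FKW]{FKW} E. Frenkel, V. Kac, M. Wakimoto, \textit{Characters and fusion rules for $W$-algebras via quantized Drinfeld--Sokolov reduction}, Comm. Math. Phys. \textbf{147} (1992).

\bibitem[G]{Genra} N. Genra, \textit{Twisted Zhu algebras}, arXiv preprint, September 2024.

\bibitem[GS]{GS} P. Goddard, A. Schwimmer, \textit{Factoring out free fermions and superconformal algebras}, Phys. Lett. B \textbf{214} (1988).

\bibitem[Ja]{Jantzen} J. C. Jantzen, \textit{Einh\"ullende Algebren halbeinfacher Lie-Algebren}, Springer, 1983.

\bibitem[Jo]{Joseph} A. Joseph, \textit{Goldie rank in the enveloping algebra of a semisimple Lie algebra, I, II}, J. Algebra \textbf{65} (1980).

\bibitem[KMP]{KMP} V. Kac, P. M\"oseneder Frajria, P. Papi, \textit{Unitarity of minimal $W$-algebras and their representations II: Ramond sector}, arXiv preprint, 2024.

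\bibitem[KRW]{KRW} V. Kac, S.-S. Roan, M. Wakimoto, \textit{Quantum reduction for affine superalgebras}, Comm. Math. Phys. \textbf{241} (2003).

\bibitem[KW1]{KW04} V. Kac, M. Wakimoto, \textit{Quantum reduction and representation theory of superconformal algebras}, Adv. Math. \textbf{185} (2004).

\bibitem[KW2]{KW05} V. Kac, M. Wakimoto, \textit{Quantum reduction in the twisted case}, Progr. Math. \textbf{237} (2005).

\bibitem[KW3]{KW08} V. Kac, M. Wakimoto, \textit{On rationality of $W$-algebras}, Transform. Groups \textbf{13} (2008).

\bibitem[KT]{KT} M. Kashiwara, T. Tanisaki, \textit{Characters of irreducible modules with non-critical highest weights over affine Lie algebras}, in: Representations and quantizations (Shanghai, 1998), 2000.

\bibitem[L1]{Losev10} I. Losev, \textit{Quantized symplectic actions and $W$-algebras}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[L2]{Losev15} I. Losev, \textit{Dimensions of irreducible modules over $W$-algebras and Goldie ranks}, Invent. Math. \textbf{200} (2015).

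\bibitem[MR]{MR} J. McConnell, J. Robson, \textit{Noncommutative Noetherian rings}, Amer. Math. Soc., 2001.

\bibitem[M]{Musson} I. Musson, \textit{A classification of primitive ideals in the enveloping algebra of a classical simple Lie superalgebra}, Adv. Math. \textbf{91} (1992).

\bibitem[P]{Premet} A. Premet, \textit{Enveloping algebras of Slodowy slices and Goldie rank}, Transform. Groups \textbf{16} (2011).

\bibitem[R]{Raskin} S. Raskin, \textit{$W$-algebras and Whittaker categories}, Selecta Math. \textbf{27} (2021).

\bibitem[S]{Skryabin} S. Skryabin, \textit{A category equivalence}, appendix to A. Premet, \textit{Special transverse slices and their enveloping algebras}, Adv. Math. \textbf{170} (2002).

\end{thebibliography}

\end{document}
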